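\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\e}{{\varepsilon}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Lyapunov Exponent at Large Coupling]{Schr\"odinger Operators over Anosov and Expanding Maps: The Lyapunov Exponent at Large Coupling}
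\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Lyapunov exponent at large coupling, at all energies, for discrete one-dimensional Schr\"odinger operators with hyperbolic base dynamics. For a mixing real-analytic Anosov diffeomorphism with SRB measure $\mu$ and any nonconstant real-analytic sampling function $f$, we show that $L(E)=\int\log|E-\lambda f|\,d\mu+O(\lambda^{-\gamma})$ uniformly in $E$, with an exponential large deviation estimate. This is a hyperbolic counterpart of the Sorets--Spencer theorem. For the doubling map and bounded measurable $f$, we show that $\inf_E L(E)\sim\log\lambda$ if and only if every level set of $f$ has measure zero.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A large potential is expected to make the transfer matrices of a one-dimensional Schr\"odinger operator grow at a rate that can be read off from the potential. Let $(\Omega,T,\mu)$ be an ergodic dynamical system, let $f:\Omega\to\R$ be bounded, and consider
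\begin{equation}\label{e.operator}
[H_x u](n)=u(n+1)+u(n-1)+\lambda f(T^nx)\,u(n).
\end{equation}
For large $\lambda$, the transfer matrix at site $n$ has norm roughly $|E-\lambda f(T^nx)|$. If these norms multiplied, the Lyapunov exponent would be close to $\int\log|E-\lambda f|\,d\mu$, and one would expect
\begin{equation}\label{e.goal}
\inf_{E\in\R}L(E)\ge c\log\lambda .
\end{equation}

The obstruction comes from resonant sites, where $|E-\lambda f(T^nx)|$ is small. They are rare, but a single one can turn the expanding direction into the contracting one and undo the growth accumulated over a long stretch. Rarity is enough to obtain a lower bound outside a small set of energies \cite{Kr,ShS}. A bound at \emph{all} energies has to use the dynamics. For independent potentials with a regular distribution, see \cite{ACS}. For circle rotations, \eqref{e.goal} is due to Herman \cite{H} when $f$ is a trigonometric polynomial, and to Sorets and Spencer \cite{SoS} when $f$ is real-analytic and nonconstant.

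Much less is known when $T$ is hyperbolic. Which sampling functions satisfy \eqref{e.goal} over the doubling map is one of the problems in Damanik's survey \cite{D}. Herman's method covers trigonometric polynomials over the doubling map and over suitable linear toral maps. The method of \cite{SoS} does not apply, as a hyperbolic map does not preserve a thin complex neighborhood of the phase space. Young \cite{Y} treated a related class of cocycles under a monotonicity condition. Zhang \cite{Z} proved \eqref{e.goal} for monotone functions over the doubling map; see also \cite{PWP}. Chiem obtained uniform positivity for monotone functions over the cat map \cite{C1} and, recently, for anti-H\"older functions \cite{C2}. Bjerkl\"ov \cite{Bj} does not need monotonicity, but works with $x\mapsto bx$ for $b\ge\lambda^3$. Avila, Damanik, and Zhang \cite{ADZ1} showed for a large class of hyperbolic models that the zeros of $L$ form a discrete set, which neither excludes zeros nor gives a lower bound. To our knowledge, \eqref{e.goal} was open for general analytic $f$ even for the doubling map and for Arnold's cat map.

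We prove \eqref{e.goal}, with the optimal leading term, for every nonconstant analytic function over every mixing analytic Anosov diffeomorphism. We also characterize the bounded measurable functions for which the optimal leading term occurs over the doubling map.

The strategy is taken from the large deviation argument of Avila, Damanik, and Zhang \cite{ADZ2}, which has two parts. First, a direction transported along an unstable leaf can follow the stable direction for a positive fraction of the time only if the stable direction is invariant under unstable holonomies, that is, only if there is an $su$-state. Second, once this is excluded, one has an estimate for the average over one long block that is uniform in the past, and a martingale converts it into an exponential estimate. In \cite{ADZ2} the sampling function is small or locally constant, so that holonomies exist, and the block estimate comes from compactness. At large coupling neither tool is available. We proceed as follows.
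\begin{itemize}
\item[(i)] On most small pieces of an unstable leaf, the solution vector at a given time is nearly constant. This replaces the unstable holonomy.
\item[(ii)] A nearly constant vector cannot follow the stable direction on all of such a piece. Otherwise a holomorphic function with a zero would be close to $1$. This replaces the absence of $su$-states.
\item[(iii)] Leaving the contracting cone is therefore far more likely than entering it. This gives the block estimate, and the martingale argument finishes the proof.
\end{itemize}
The comparison of entrances and exits in (iii) is in the spirit of the work of Blumenthal, Xue, and Young \cite{BXY} on randomly perturbed maps.

The results are stated in Section~\ref{s.results}. Section~\ref{s.nondet} treats potentials that are not determined by their past, for which (iii) can be carried out directly. Section~\ref{s.ldt} treats Anosov diffeomorphisms and is the main part of the paper. The applications are proved in Section~\ref{s.appl}.

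\section{The Setting and the Main Results}\label{s.results}

\subsection{The Base Dynamical System}\label{ss.base}

Our main class of base dynamics is the following. Let $\Omega$ be a compact connected real-analytic manifold, $T$ a topologically mixing real-analytic Anosov diffeomorphism of $\Omega$, and $\mu$ its SRB measure. If $T$ preserves volume, then $\mu$ is the volume. We use an adapted metric, in which $T^{-1}$ contracts distances along unstable leaves by a factor $\theta<1$. Let $k$ be the dimension of the leaves $W^u(x)$, and let $W^u_r(x)$ be the open ball of radius $r$ in the leaf. Write
\[
\I=[-1,1]^k,\qquad \Delta(r)=\{z\in\C^k:\ |z_i|<r\text{ for all }i\},
\]
and let $|\cdot|$ denote Lebesgue measure on $\I$.

There are uniformly bi-Lipschitz analytic embeddings $\phi_x:(-4,4)^k\to W^u(x)$ with $\phi_x(0)=x$, and constants $\rho,C,n_0$, such that $W^u_{4\rho}(x)\subset\phi_x(\I)$ and the following hold.
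\begin{itemize}
\item[(U1)] For the given analytic function $f$, all $x$, and all $n\ge0$, the function $f\circ T^{-n}\circ\phi_x$ extends holomorphically to $\Delta(4)$ and is bounded there by $C$.
\item[(U2)] If $y=\phi_x(s)$ with $s\in\I$, and $n\ge n_0$, then $\phi_x^{-1}\circ T^{-n}\circ\phi_{T^ny}$ extends holomorphically to $\Delta(4)$, with values in $s+\Delta(C\theta^n)$.
\item[(U3)] If $n\ge0$ and $T^ny,T^ny'\in W^u_{4\rho}(x)$, then the unstable Jacobians of $T^n$ at $y$ and $y'$ differ by a factor of at most $C$.
\item[(U4)] For all $x,x_*\in\Omega$ and $m\ge n_0$, there is $y\in W^u_{\rho/8}(x)$ such that $d(T^my,x_*)\le C\theta^m$. Every unstable leaf is dense.
\item[(U5)] For every Borel set $S$, we have $\mu(S)\le C\sup_x|\{s\in\I:\phi_x(s)\in S\}|$.
\end{itemize}

These facts are standard; see \cite{Bo,KH}. For (U4), recall that a fixed iterate of $W^u_{\rho/8}(x)$ meets every local stable manifold, and apply this to the one through a preimage of $x_*$. For (U1) and (U2), run the Hadamard--Perron graph transform on holomorphic Lipschitz graphs in complexified charts. The local unstable manifolds then extend to holomorphic graphs of uniform size, and $T^{-1}$ maps each of them into the next one by a contraction. One obtains $\phi_x$ by restricting and rescaling the graph at $x$. The map in (U2) is well defined because $T^{-n}\circ\phi_{T^ny}$ has small image and takes values in the graph at $x$ at real points, hence at all points. For a toral automorphism, $\phi_x$ is affine.

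Our second class is described in terms of the potential alone.

\begin{definition}
A stationary process $(V_n)_{n\in\Z}$ is \emph{nondeterministic} if $V_0$ is not almost surely equal to a measurable function of $(V_n)_{n<0}$, or if the same is true with $(V_n)_{n>0}$ in place of $(V_n)_{n<0}$.
\end{definition}

\subsection{The Associated Cocycles}

Let $(V_n)$ be a bounded real stationary process, for example $V_n=f(T^nx)$. Given $\lambda>0$ and $E\in\R$, put
\[
a_n=E-\lambda V_n,\qquad
A_n=\begin{pmatrix}a_{n-1}&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_0&-1\\1&0\end{pmatrix},\qquad
L(E)=\lim_{n\to\infty}\frac1n\,\E\log\|A_n\|.
\]
Transposing a factor is the same as conjugating it by $\mathrm{diag}(1,-1)$. Hence $L(E)$ does not change when time is reversed. We write $\log^\pm t=\max(\pm\log t,0)$.

\subsection{The Main Results}

\begin{theorem}\label{t.main}
Let $(\Omega,T,\mu)$ be an Anosov system as in Section~\ref{ss.base}, and let $f:\Omega\to\R$ be real-analytic and nonconstant. There are $\gamma,\lambda_0,C>0$ such that for all $\lambda\ge\lambda_0$ and all $E\in\R$,
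\[
\Big|L(E)-\int\log|E-\lambda f|\,d\mu\Big|\le\lambda^{-\gamma}.
\]
In particular, $\inf_{E\in\R}L(E)\ge\log\lambda-C$.
\end{theorem}

This is a consequence of a large deviation estimate, which compares the cocycle with a Birkhoff sum.

\begin{theorem}\label{t.ldt}
In the setting of Theorem~\ref{t.main}, for all $\lambda\ge\lambda_0$, $E\in\R$, and $n\ge1$,
\[
\mu\Big\{x:\Big|\frac1n\log\|A_n(x)\|-\frac1n\sum_{i=0}^{n-1}\log^+|E-\lambda f(T^ix)|\Big|>\tfrac12\lambda^{-\gamma}\Big\}\le Ce^{-n/\lambda^2}.
\]
\end{theorem}

For nondeterministic potentials no regularity is needed.

\begin{theorem}\label{t.nondet}
Let $(V_n)$ be bounded, stationary, ergodic, and nondeterministic. Then
\begin{equation}\label{e.limit}
\lim_{\lambda\to\infty}\ \inf_{E\in\R}\frac{L(E)}{\log\lambda}=1
\end{equation}
if and only if the distribution of $V_0$ has no atoms.
\end{theorem}

\begin{remark}
Theorem~\ref{t.nondet} does not replace Theorem~\ref{t.main}. For a typical smooth $f$, finitely many consecutive values of $f$ determine the point. Over an invertible map, the potential is then deterministic. Analyticity is used throughout Section~\ref{s.ldt}, and we make no claim about finitely smooth $f$ over Anosov maps or about equilibrium states other than the SRB measure.
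\end{remark}

We single out the two standard examples.

\begin{coro}\label{c.cat}
Let $T$ be Arnold's cat map, or any hyperbolic toral automorphism, with Lebesgue measure. If $f$ is real-analytic and nonconstant, then $\inf_EL(E)=\log\lambda+O(1)$ as $\lambda\to\infty$.
\end{coro}

\begin{coro}\label{c.doubling}
Let $T$ be the doubling map with Lebesgue measure, and let $f$ be bounded and measurable. Then \eqref{e.limit} holds if and only if every level set of $f$ has measure zero.
\end{coro}

The proof of Theorem~\ref{t.nondet} also applies to the forced standard map
\[
F_\xi(\vartheta,\vartheta')=(2\vartheta-\vartheta'+\lambda\sin\vartheta+\xi,\ \vartheta),\qquad(\vartheta,\vartheta')\in(\R/2\pi\Z)^2.
\]

\begin{coro}\label{c.standard}
Fix a stationary, ergodic, nondeterministic process $(\xi_n)$ with values in $\R/2\pi\Z$. The top Lyapunov exponent of $F_{\xi_{n-1}}\circ\dots\circ F_{\xi_0}$, averaged over the process and over area, is $(1+o(1))\log\lambda$ as $\lambda\to\infty$. This holds in particular for $\xi_n=\e\cos(2\pi2^nx)$, with any fixed $0<\e<1$.
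\end{coro}

\begin{remark}
Bounds of this order are known for independent noise with a density \cite{BXY}, for noise spread over sufficiently many points \cite{Ch}, and for hyperbolic forcing whose expansion dominates $\lambda$ \cite{BC}. Corollary~\ref{c.standard} needs none of these conditions. Unlike \cite{BXY}, it does not allow the forcing to shrink with $\lambda$.
\end{remark}

\section{Nondeterministic Potentials -- Proof of Theorem~\ref{t.nondet}}\label{s.nondet}

\subsection{Regular Times}

The notation of this subsection is used for the rest of the paper, and $\lambda$ is always large. Define
\[
u_{-1}=0,\quad u_0=1,\quad u_{i+1}=a_iu_i-u_{i-1},\qquad v_i=\binom{u_i}{u_{i-1}}=A_i\binom10 .
\]

\begin{definition}
A time $i\ge0$ is \emph{resonant} if $|a_i|<2\lambda^{1/2}$, and \emph{expanding} if $|u_i|\ge2|u_{i-1}|$. It is \emph{regular} if $|a_i|\ge\lambda^{1/2}$ and $|u_i|\ge|u_{i-1}|$. We put $b_i=0$ if $i$ is expanding and $b_i=1$ otherwise.
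\end{definition}

Time $0$ is expanding, and a nonresonant expanding time is regular. The recursion gives
\begin{align}
i\text{ regular}&\ \Longrightarrow\ b_{i+1}=0,\label{e.forward}\\
i\text{ nonresonant and }b_{i+1}=1&\ \Longrightarrow\ u_i\ne0\text{ and }\Big|\frac{u_{i-1}}{a_iu_i}-1\Big|\le\lambda^{-1/2}.\label{e.backward}
\end{align}
In the second case $|u_i|\le\lambda^{-1/2}|u_{i-1}|$, and so $b_i=1$.

\begin{lemma}\label{l.count}
Let $J_n$ be the number of times in $[0,n)$ that are not regular, and let $\Gamma\ge2+\sup_i|a_i|$. Then
\[
\Big|\log\|A_n\|-\sum_{i=0}^{n-1}\log^+|a_i|\Big|\le2n\lambda^{-1/2}+2J_n\log\Gamma .
\]
\end{lemma}

\begin{proof}
The upper bound on $\|A_n\|$ follows from $\|A_n\|\le\prod(|a_i|+1)$. For the lower bound, use $\|A_n\|\ge\|v_n\|_\infty$ and $\|v_0\|_\infty=1$. The increment $\log\|v_{i+1}\|_\infty-\log\|v_i\|_\infty$ is at least $\log(|a_i|-1)\ge\log|a_i|-2\lambda^{-1/2}$ if $i$ is regular. In any case it is at least $-\log\Gamma\ge\log^+|a_i|-2\log\Gamma$.
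\end{proof}

If resonances cannot occur at the energy $E$, then $J_n=0$ by \eqref{e.forward}. If they can, then $|E|\le C\lambda$ and we may take $\Gamma=C\lambda$.

\subsection{Entrances and Exits}

\begin{prop}\label{p.nondet}
Let $(V_n)$ be stationary with $|V_n|\le B$, and let $(\CF_n)_{n\ge0}$ be a filtration such that $V_0,\dots,V_{n-1}$ are $\CF_n$-measurable. Let $0<\delta<1$, and let $Y_n\in\CF_n$ be events on which the conditional law of $V_n$ given $\CF_n$ assigns mass at most $1-\delta$ to every interval of length $\delta$. For an integer $S\ge1$, put
\[
\sigma=\sup_n\bbP\Big(\bigcap_{i=n}^{n+S-1}Y_i^c\Big),\qquad q=\sup_{t\in\R}\bbP\big(|V_0-t|<2\lambda^{-1/2}\big).
\]
Then for all large $\lambda\ge4/\delta$ and all $E$, with $C=C(B)$,
\[
\big|L(E)-\E\log^+|a_0|\big|\le2\lambda^{-1/2}+2\big(\sigma+3Sq/\delta\big)\log(C\lambda).
\]
\end{prop}

\begin{proof}
Let $e_i=b_i(1-b_{i+1})$ be the indicator of an exit at time $i$. By \eqref{e.forward},
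\[
e_i\le b_i-b_{i+1}+\one[i\text{ is resonant}].
\]
As $b_0=0$, summation gives $\sum_{i<N}\E e_i\le Nq$.

The condition $b_{i+1}=1$ reads $|a_iu_i-u_{i-1}|<2|u_i|$. It confines $V_i$ to an $\CF_i$-measurable interval of length at most $4/\lambda\le\delta$. Hence $\E e_i\ge\delta\,\E[b_i\one_{Y_i}]$.

Suppose that $b_n=1$ and that $Y_i$ occurs for some $i\in[n,n+S)$. Then either there is an exit in $[n,i)$, or $b_i\one_{Y_i}=1$. Therefore
\[
\E b_n\le\sigma+\frac2\delta\sum_{i=n}^{n+S-1}\E e_i,
\qquad\text{and so}\qquad
\limsup_{N\to\infty}\frac1N\sum_{n<N}\E b_n\le\sigma+\frac{2Sq}\delta .
\]
A time that is not regular is resonant or has $b_n=1$, so Lemma~\ref{l.count} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.nondet}]
If $V_0$ has an atom of mass $\alpha$ at $t$, then
\[
L(\lambda t)\le\E\log(|a_0|+1)\le(1-\alpha)\log(C\lambda),
\]
and \eqref{e.limit} fails.

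Suppose there are no atoms. Reversing time if necessary, we may assume that the conditional law of $V_0$ given the past is, with positive probability, not a point mass. So for some $\delta>0$ there is a past-measurable event $Y_0$ of positive probability on which this law assigns mass at most $1-\delta$ to every interval of length $\delta$. Let $Y_n$ be its shifts, and let $\CF_n$ be generated by $(V_i)_{i<n}$. By ergodicity, $\sigma\to0$ as $S\to\infty$. Since there are no atoms, $q\to0$ as $\lambda\to\infty$. Proposition~\ref{p.nondet} now gives $L(E)=\E\log^+|a_0|+o(\log\lambda)$, uniformly in $E$. For every $\e>0$ and $\lambda>1/\e$,
\[
\E\log^+|a_0|\ge\Big(1-\sup_t\bbP(|V_0-t|<\e)\Big)\log(\e\lambda).
\]
Together with $L(0)\le\log\lambda+C$, this proves \eqref{e.limit}.
\end{proof}

\section{Large Deviation Estimates -- Proof of Theorems~\ref{t.main} and~\ref{t.ldt}}\label{s.ldt}

In this section $V_n=f(T^nx)$, with $(\Omega,T,\mu)$ and $f$ as in Theorem~\ref{t.main}. Constants depend only on these data.

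\subsection{Estimates for Analytic Functions}

The three lemmas of this subsection are of a classical type. We include proofs of the forms that we need.

\begin{lemma}\label{l.psh}
There are $\tau_0,C>0$ such that the following hold for every plurisubharmonic function $g\le0$ on $\Delta(4)$.
\begin{itemize}
\item[(a)] If $\max_\I g\ge-1$, then $\int_\I e^{-\tau_0g(s)}\,ds\le C$.
\item[(b)] If $g$ is continuous and $0<r\le1/2$, then
\[
\int_\I\Big(\sup_{s+\Delta(r)}g-g(s)\Big)\,ds\le Cr^{1/2}|g(0)|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use the Riesz representation in one variable \cite{R}. Let $D'\Subset D$ be discs, and let $w\le0$ be subharmonic in $D$ with $w\ge-1$ at some point of $D'$. Then on $D'$,
\begin{equation}\label{e.riesz}
w(z)=\int_D\log|z-\zeta|\,d\nu(\zeta)+h(z),\qquad\nu\ge0,\quad\nu(D)+\|h\|_{C^1(D')}\le C(D,D').
\end{equation}

(a) Take $s_0\in\I$ with $g(s_0)\ge-1$. For $s\in\partial\I$, the function $w(z)=g(s_0+z(s-s_0))$ is subharmonic for $|z|<3/2$. By \eqref{e.riesz} and Jensen's inequality, $\int_0^1e^{-\tau_0w}\le C$ if $\tau_0\nu(D)\le1/2$. Now integrate in polar coordinates centered at $s_0$.

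(b) Let $w\le0$ be subharmonic for $|z|<4$, and normalize it by $\max_{[-1,1]}w=-1$. For $s\in[-1,1]$, \eqref{e.riesz} gives
\[
\sup_{|z|\le r}w(s+z)-w(s)\le Cr+\int\log\Big(1+\frac r{|s-\zeta|}\Big)d\nu(\zeta).
\]
Since $\log(1+t)\le t^{1/2}$, integrating and undoing the normalization yields
\begin{equation}\label{e.onevar}
\int_{-1}^1\Big(\sup_{|z|\le r}w(s+z)-w(s)\Big)ds\le Cr^{1/2}\int_{-1}^1|w(s)|\,ds.
\end{equation}
Put $g_0=g$, and let $g_i$ be the supremum of $g_{i-1}$ over discs of radius $r$ in the $i$th variable. Then $g\le g_{i-1}\le0$, and $g_{i-1}$ is subharmonic in $z_i$ for $|z_i|<4$. Apply \eqref{e.onevar} in that variable and integrate over the others. This gives $\int_\I(g_i-g_{i-1})\le Cr^{1/2}\int_\I|g|$. Sum over $i$, and note that $\int_\I|g|\le C|g(0)|$ by (a).
\end{proof}

\begin{lemma}\label{l.f}
There are $\tau\in(0,1]$ and $C,C_1>0$ such that for all $x\in\Omega$ and $t\in\R$:
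\begin{itemize}
\item[(a)] $|\{s\in\I:|f(\phi_x(s))-t|<\e\}|\le C\e^\tau$ for all $\e>0$.
\item[(b)] If $r>0$ is small and $|f(x)-t|\le r^{C_1}$, then $f\circ\phi_x-t$ has a zero in $\Delta(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $|t|\le\|f\|_\infty+1$. If $f$ were constant on some $W^u_\rho(x)$, it would be constant on the whole leaf by analyticity, and hence on $\Omega$ by (U4). The oscillation of $f$ on $W^u_\rho(x)$ is continuous in $x$, so it is bounded below. By (U1), for a suitable $C$ the function $g=\log(|f\circ\phi_x-t|/C)$ is negative on $\Delta(4)$, and $\max_\I g$ is bounded below. Thus (a) follows from Lemma~\ref{l.psh}(a).

By (a), there is $s\in[-r/2,r/2]^k$ with $|g(s)|\le C\log(1/r)$. If there is no zero in $\Delta(r)$, then $z\mapsto-g(zs)$ is positive and harmonic for $|z|<2$. Harnack's inequality gives $|g(0)|\le3C\log(1/r)$. This contradicts the hypothesis of (b) if $C_1$ is large.
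\end{proof}

\begin{lemma}\label{l.sampling}
Let $M$ be large and $r=M^{-3}$. Let $G$ be holomorphic on $\Delta(4)$ with $|G|\le e^M$. Suppose that for every $s\in\I$, the set $\I\cap(s+[-r,r]^k)$ contains a point at which $|G|\le1/10$. Then $|G|<1$ on $\Delta(r)$.
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $G$ of total degree $d=\lceil2M\rceil$. Cauchy's estimates on complex lines through $0$ give $|G-P|\le1/100$ on the closure of $\Delta(1)$. Let $S=\max_\I|P|$. Markov's inequality for polynomials gives $\max_\I|\partial^\alpha P|\le d^{2|\alpha|}S$. Hence $S\le11/100+kd^2rS$, and so $S\le1/5$. Expanding at $0$, we obtain $|P|\le Se^{kd^2r}\le1/2$ on $\Delta(r)$.
\end{proof}

\subsection{Reduction to Counting Regular Times}

With $\tau$ from Lemma~\ref{l.f}, put $\eta=\lambda^{-\tau/3}$. The central estimate holds on every unstable leaf.

\begin{prop}\label{p.leaf}
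For all large $\lambda$, all $E\in\R$, all $x\in\Omega$, and all $n\ge1$,
\[
|\{s\in\I:\ J_n(\phi_x(s))>8\eta n\}|\le Ce^{-n/\lambda^2}.
\]
\end{prop}

\begin{proof}[Proof of Theorems~\ref{t.ldt} and~\ref{t.main}]
By (U5), we have $J_n\le8\eta n$ outside a set of $\mu$-measure $Ce^{-n/\lambda^2}$. Lemma~\ref{l.count} and the comment after it then give Theorem~\ref{t.ldt}, with $\gamma=\tau/4$. Integrating and letting $n\to\infty$, we find
\[
\Big|L(E)-\int\log^+|E-\lambda f|\,d\mu\Big|\le\tfrac12\lambda^{-\gamma}.
\]
By Lemma~\ref{l.f}(a) and (U5), we have $\mu\{|f-t|<\e\}\le C\e^\tau$. Therefore
\[
\int\log^-|E-\lambda f|\,d\mu\le C\lambda^{-\tau}\qquad\text{and}\qquad\int\log|f-E/\lambda|\,d\mu\ge-C,
\]
and Theorem~\ref{t.main} follows.
\end{proof}

It remains to prove Proposition~\ref{p.leaf}. If resonances cannot occur, then $J_n=0$. So we assume from now on that there is a point $x_*$ with
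\begin{equation}\label{e.xstar}
|f(x_*)-t|<2\lambda^{-1/2},\qquad\text{where }t=E/\lambda .
\end{equation}
By (U1), we can fix $\Gamma=C\lambda$ that bounds the $a_i$, the one-step matrices, and their inverses on all the complex domains below. We use the time scales
\[
j=\lceil\log^2\lambda\rceil,\qquad\ell=\lceil\lambda^\tau\rceil,\qquad K=2j\ell .
\]
Note that $\theta^j$ is smaller than any fixed power of $1/\lambda$.

\subsection{The Filtration}

Fix an unstable leaf $W$ and a final time $n_*\in K\Z_+$. The multiples of $j$ in $[0,n_*]$ are called \emph{levels}. We construct nested partitions of $W$ in the manner of Christ's dyadic cubes \cite{Chr}.

For each level $n$, choose a maximal $\rho$-separated set $Z_n\subset T^nW$. Choose also a Borel partition $\{U_z\}_{z\in Z_n}$ of $T^nW$ that assigns to each point a nearest element of $Z_n$. Put $Q_z=T^{-n_*}U_z$ for $z\in Z_{n_*}$, and going downward put
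\[
Q_z=\bigcup\{Q_{z'}:\ z'\in Z_{n+j},\ T^{-j}z'\in U_z\},\qquad z\in Z_n .
\]
The sets $Q_z$, $z\in Z_n$, are the \emph{cells of level $n$}. The set $U_z$ contains $W^u_{\rho/2}(z)$ and lies within distance $\rho$ of $z$. Since $\theta^j\le1/8$, downward induction gives
\begin{equation}\label{e.cells}
W^u_{\rho/4}(z)\subset T^nQ_z\subset W^u_{2\rho}(z).
\end{equation}

The set $\phi_x(\I)$ is covered by a bounded number of cells of level $0$ in its leaf. So it suffices to work on one such cell, with normalized leaf volume $\bbP$. Let $\CF_n$ be generated by the cells of level $n$, and let $\E_n$ and $\bbP_n$ denote conditional expectation and conditional probability given $\CF_n$. By (U3) and \eqref{e.cells}, given a cell $Q$ of level $n$, the point $T^ny$ has a density on $T^nQ$ that lies between $C^{-1}$ and $C$. We use the charts
\[
\psi_{y,n}=T^{-n}\circ\phi_{T^ny}.
\]
By \eqref{e.cells}, $Q\subset\psi_{y,n}(\I)$ for \emph{every} $y\in Q$.

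Let $\CR_n$ be the event that some time in $[n,n+2j)$ is resonant.

\begin{lemma}\label{l.res}
For every level $n$, we have $\bbP_n(\CR_n)\le Cj\lambda^{-\tau/2}$.
\end{lemma}

\begin{proof}
Let $Q$ be a cell of level $n$, let $i\ge n$, and choose a maximal $\rho$-separated subset $\{z\}$ of $T^iQ$. The balls $W^u_\rho(z)$ cover $T^iQ$. By Lemma~\ref{l.f}(a) and (U3), the part of $T^{n-i}W^u_\rho(z)$ on which time $i$ is resonant has volume at most $C\lambda^{-\tau/2}$ times that of $T^{n-i}W^u_{\rho/2}(z)$. The latter sets are disjoint and lie in a ball of radius $3\rho$. Sum over $z$, and then over $i$.
\end{proof}

\subsection{Flat Cells}

For $m\ge n$, the map $v_n\circ\psi_{y,m}$ extends holomorphically to $\Delta(4)$ by (U1). The extension does not vanish, because $\det A_n=1$. Define
\[
D_{n,m}(y)=\sup_{\Delta(4)}\log\|v_n\circ\psi_{y,m}\|-\log\|v_n(y)\|\ \ge0 .
\]
If $m$ is a level, let $\CD_{n,m}$ be the $\CF_m$-measurable function whose value on a cell of level $m$ is the infimum of $D_{n,m}$ over that cell. Write $\CD_n=\CD_{n,n}$. Since $v_0$ is constant, $\CD_0=0$.

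\begin{definition}
Let $n<n_*$ be a level. A cell of level $n+j$ is \emph{flat} if $\CD_{n,n+j}<10^{-4}$ on it. Let $\CS_n$ be the union of the cells of level $n+j$ that are not flat.
\end{definition}

\begin{lemma}\label{l.drift}
For every level $n<n_*$,
\[
\bbP_n(\CS_n)\le\lambda^{-10}\CD_n\qquad\text{and}\qquad\E_n\CD_{n+j}\le\lambda^{-10}\CD_n+\lambda/2 .
\]
Consequently, $\E_n\CD_m\le\lambda^{-10}\CD_n+\lambda$ for all levels $m>n$.
\end{lemma}

\begin{proof}
Let $Q$ be a cell of level $n$, and let $y\in Q$. Put
\[
g=\log\|v_n\circ\psi_{y,n}\|-\sup_{\Delta(4)}\log\|v_n\circ\psi_{y,n}\|.
\]
This function is continuous, plurisubharmonic, and nonpositive, and $|g(0)|=D_{n,n}(y)$. If $y'=\psi_{y,n}(s)\in Q$, then (U2) gives
\[
\CD_{n,n+j}(y')\le D_{n,n+j}(y')\le\sup_{s+\Delta(C\theta^j)}g-g(s).
\]
Given $Q$, the variable $s\in\I$ has a bounded density. Apply Lemma~\ref{l.psh}(b), and take the infimum over $y\in Q$. This gives
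\[
\E_n\CD_{n,n+j}\le C\theta^{j/2}\CD_n\le10^{-4}\lambda^{-10}\CD_n ,
\]
and the first claim follows. The vector $v_{n+j}$ is obtained from $v_n$ by $j$ one-step matrices, so $\CD_{n+j}\le\CD_{n,n+j}+2j\log\Gamma$. This gives the second claim, and the last one follows by iteration.
\end{proof}

\begin{lemma}\label{l.flat}
Let $Q$ be a flat cell of level $n+j$, and let $y_0\in Q$ satisfy $D_{n,n+j}(y_0)<10^{-4}$. Then
\begin{equation}\label{e.flat}
\|v_n\circ\psi_{y_0,n+j}-v_n(y_0)\|\le\tfrac1{20}\|v_n(y_0)\|\qquad\text{on }\Delta(2).
\end{equation}
In particular:
\begin{itemize}
\item[(a)] If time $n$ is expanding at some point of $Q$, then $|u_n|\ge|u_{n-1}|$ on all of $Q$.
\item[(b)] If $|u_n|\le\frac1{10}|u_{n-1}|$ at some point of $Q$, then $|u_n|<|u_{n-1}|$ on all of $\Delta(2)$ in the chart $\psi_{y_0,n+j}$, and hence on all of $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w=v_n\circ\psi_{y_0,n+j}/\|v_n(y_0)\|$ and $\kappa=\exp(10^{-4})$, so that $\|w\|\le\kappa$. The function $h=\kappa-\operatorname{Re}\langle w,w(0)\rangle$ is nonnegative and pluriharmonic on $\Delta(4)$, and $h(0)=\kappa-1$. Harnack's inequality on complex lines through $0$ gives $h\le3(\kappa-1)$ on $\Delta(2)$. There,
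\[
\|w-w(0)\|^2\le\kappa^2+1-2(\kappa-h)\le\kappa^2+4\kappa-5<\tfrac1{400}.
\]
This proves \eqref{e.flat}. So on $\Delta(2)$ we have $0.95\le\|w\|\le1.05$, and any two values of $w$ differ by at most $0.1$.

In case (a), the coordinates of $w$ at the given point satisfy $|w_1|\ge0.84$ and $|w_2|\le0.47$. In case (b), they satisfy $|w_1|\le0.11$ and $|w_2|\ge0.94$. Both conclusions follow.
\end{proof}

\subsection{Leaving the Contracting Cone}

Let
\[
\CB_n=\{b_n=1\},\qquad\CT_n=\{b_{n+2j}=1\}\setminus\CR_n .
\]
On $\CT_n$, \eqref{e.backward} applies at all times in $[n,n+2j)$. Thus $\CT_n\subset\CB_n$, and $\CT_n$ consists of points at which the solution follows the stable direction through the whole block. The next lemma shows that this cannot happen on all of a flat cell. It takes the place of the absence of $su$-states in \cite{ADZ2}.

\begin{lemma}\label{l.exit}
There is $C_2>0$ such that, with $p=(\log\lambda)^{-C_2}$, every flat cell $Q$ of level $n+j$ that meets $\CT_n$ satisfies
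\[
\bbP(\CB_n\setminus\CT_n\mid Q)\ge p .
\]
\end{lemma}

\begin{proof}
Choose $y_0$ as in Lemma~\ref{l.flat}. At a point of $\CT_n$ we have $|u_n|\le\lambda^{-1/2}|u_{n-1}|$, so part (b) of that lemma applies. In particular $Q\subset\CB_n$. We must find a subset of $Q$ of conditional probability at least $p$ that misses $\CT_n$.

Put $M=\log^4\lambda$ and $r=M^{-3}$. Let $m=\lceil C_3\log\log\lambda\rceil$ with a large constant $C_3$, and let $N=n+j+m$. Then $N<n+2j$. Write $Q=Q_z$. By (U4), there is $y_1$ with
\[
T^{n+j}y_1\in W^u_{\rho/8}(z),\qquad d(T^Ny_1,x_*)\le C\theta^m .
\]
Let $\psi=\psi_{y_1,N}$. The set $T^{n+j}\psi(\I)$ has diameter at most $C\theta^m$, so $\psi(\I)\subset Q$ by \eqref{e.cells}. By \eqref{e.xstar} and the choice of $m$,
\[
|f(T^Ny_1)-t|\le C\theta^m+2\lambda^{-1/2}\le r^{C_1}.
\]
By Lemma~\ref{l.f}(b), the function $a_N\circ\psi=\lambda(t-f\circ\phi_{T^Ny_1})$ has a zero $z_0\in\Delta(r)$.

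By (U2), $\psi_{y_0,n+j}^{-1}\circ\psi$ maps $\Delta(4)$ into $\Delta(2)$. By Lemma~\ref{l.flat}(b), the function $u_{n-1}\circ\psi$ therefore has no zeros in $\Delta(4)$, and $\|v_n\|\le2|u_{n-1}|$ there. Together with (U1), this shows that
\[
G=\Big(\frac{u_N}{u_{n-1}}\prod_{i=n}^Na_i-1\Big)\circ\psi
\]
is holomorphic on $\Delta(4)$, and that
\[
|G|\le1+2\Gamma^{2(N-n)+1}\le e^M,\qquad G(z_0)=-1 .
\]
On the other hand, let $s\in\I$ be such that $\psi(s)\in\CT_n$. Multiplying the ratios in \eqref{e.backward} for $i=n,\dots,N$, we get
\[
|G(s)|\le Cj\lambda^{-1/2}\le\tfrac1{10}.
\]
Since $|G(z_0)|=1$, the hypothesis of Lemma~\ref{l.sampling} must fail. So there is $s\in\I$ such that the image under $\psi$ of $\I\cap(s+[-r,r]^k)$ misses $\CT_n$. This part of $\I$ has measure at least $r^k$, and the unstable Jacobian of $T^m$ is at most $C^m$. Hence its image has conditional probability at least $C^{-m-1}r^k\ge(\log\lambda)^{-C_2}$ in $Q$.
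\end{proof}

\subsection{Proof of Proposition~\ref{p.leaf}}

A \emph{block} is an interval $[n,n+2j)$, where $n$ is a multiple of $2j$. As in \cite{ADZ2}, we first estimate an average over a long interval, uniformly in the past, and then pass to a martingale.

We need a version of the event ``the block is regular'' that is adapted to the filtration. Suppose $n+3j\le n_*$. Put $\chi_n(y)=0$ if $y\notin\CS_n$ and the cell of level $n+3j$ containing $y$ contains a point outside $\CB_n\cup\CR_n$. Put $\chi_n(y)=1$ otherwise. Then $\chi_n$ is $\CF_{n+3j}$-measurable, and
\begin{equation}\label{e.chi}
\chi_n\le b_n+\one_{\CR_n}+\one_{\CS_n}.
\end{equation}
If $\chi_n(y)=0$, then all times in the block are regular for $y$. Indeed, $|u_n|\ge|u_{n-1}|$ at $y$ by Lemma~\ref{l.flat}(a). For $n\le i<n+2j$, the function $a_i$ varies by at most $C\lambda\theta^j<1$ on a cell of level $n+3j$, so $|a_i(y)|\ge\lambda^{1/2}$. The claim now follows from \eqref{e.forward}.

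Each interval $[lK,(l+1)K)\subset[0,n_*)$ consists of $\ell$ blocks. Define
\[
X_l=\frac1\ell\Big(1+\sum_{i=0}^{\ell-2}\chi_{lK+2ji}\Big)\in[0,1].
\]
Then $X_l$ is $\CF_{(l+1)K}$-measurable, and at most $KX_l$ times in this interval are not regular.

\begin{lemma}\label{l.block}
We have $\E_{lK}X_l\le\eta+\lambda^{-9}\CD_{lK}$.
\end{lemma}

\begin{proof}
Let $[n,n+2j)$ be one of the first $\ell-1$ blocks. Summing Lemma~\ref{l.exit} over cells gives
\[
\bbP_n(\CT_n\setminus\CS_n)\le p^{-1}\,\bbP_n(\CB_n\setminus\CT_n).
\]
Therefore $\E_nb_n\le\bbP_n(\CS_n)+2p^{-1}\bbP_n(\CB_n\setminus\CT_n)$. Next,
\[
\one_{\CB_n\setminus\CT_n}\le b_n-b_{n+2j}+2\cdot\one_{\CR_n}.
\]
On $\CR_n$ the right-hand side is at least $1$. Off $\CR_n$ equality holds, because there $b_n=0$ implies $b_{n+2j}=0$. Combining these inequalities with \eqref{e.chi} and Lemmas~\ref{l.res} and~\ref{l.drift}, we obtain
\[
\E_n\chi_n\le2\lambda^{-10}\CD_n+\frac2p\,\E_n[b_n-b_{n+2j}]+\frac{Cj}p\,\lambda^{-\tau/2}.
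\]
Apply $\E_{lK}$ and sum over the blocks. The middle terms telescope, and $\E_{lK}\CD_n\le\CD_{lK}+\lambda$ by Lemma~\ref{l.drift}. Thus
\[
\E_{lK}X_l\le\frac1\ell+2\lambda^{-10}(\CD_{lK}+\lambda)+\frac2{p\ell}+\frac{Cj}p\,\lambda^{-\tau/2}.
\]
Since $j$ and $1/p$ are bounded by powers of $\log\lambda$, and $\ell\ge\lambda^\tau$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.leaf}]
The dependence of Lemma~\ref{l.block} on $\CD_{lK}$ is absorbed by the weight $\Phi_l=1+\lambda^{-2}\CD_{lK}$. For $0\le X\le1$ we have $e^X\le1+2X\le3$. By Lemmas~\ref{l.block} and~\ref{l.drift},
\begin{align*}
\E_{lK}\big[e^{X_l}\Phi_{l+1}\big]
&\le1+2\big(\eta+\lambda^{-9}\CD_{lK}\big)+3\lambda^{-2}\big(\lambda^{-10}\CD_{lK}+\lambda\big)\\
&\le1+3\eta+\lambda^{-2}\CD_{lK}\ \le\ e^{3\eta}\Phi_l .
\end{align*}
Hence $\Phi_l\exp(X_0+\dots+X_{l-1}-3\eta l)$ is a supermartingale, and it starts at $\Phi_0=1$. Since $\Phi_l\ge1$, for $l_*=n_*/K$ we get
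\[
\bbP\big(X_0+\dots+X_{l_*-1}>4\eta l_*\big)\le e^{-\eta l_*}.
\]
Given $n\ge K$, choose $l_*=\lceil n/K\rceil$. Outside an event of probability at most $e^{-\eta n/K}$, we then have $J_n\le4\eta l_*K\le8\eta n$. Moreover, $\eta/K\ge\lambda^{-2}$ because $\tau\le1$. For $n<K\le\lambda^2$, the proposition holds trivially with a suitable $C$.
\end{proof}

\section{Applications -- Proof of Corollaries~\ref{c.cat}, \ref{c.doubling}, and~\ref{c.standard}}\label{s.appl}

A hyperbolic toral automorphism is analytic and mixing, and its SRB measure is Lebesgue measure. So Corollary~\ref{c.cat} follows from Theorem~\ref{t.main} and the bound $L(0)\le\log\lambda+C$.

For Corollary~\ref{c.doubling}, extend $V_n=f(2^nx)$ to a stationary process on $\Z$. If $f$ is almost everywhere constant, both conditions in the corollary fail. Otherwise the process is nondeterministic, as in the work of Damanik and Killip \cite{DK}. Indeed, suppose that $V_0$ were a function of $(V_n)_{n\ge1}$. By induction it would be a function of $(V_n)_{n\ge m}$ for every $m$. It would then be measurable with respect to the tail of the binary digits of $x$, and hence constant. So Theorem~\ref{t.nondet} applies.

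For Corollary~\ref{c.standard}, write an orbit as a solution of
\[
\vartheta_{n+1}+\vartheta_{n-1}=2\vartheta_n+\lambda\sin\vartheta_n+\xi_n .
\]
Each $F_\xi$ preserves area. So if one pair $(\vartheta_n,\vartheta_{n-1})$ is uniformly distributed and independent of $(\xi_i)_{i\in\Z}$, then all pairs are, and the joint process is stationary. The derivative cocycle is the Schr\"odinger cocycle with $E=2$ and $V_n=-\cos\vartheta_n$. The equation is symmetric under time reversal. We may therefore assume that the conditional law $\nu_n$ of $\xi_{n-1}$ given $(\xi_i)_{i\le n-2}$ is, with positive probability, not a point mass.

Let $\CF_n$ be generated by $\vartheta_{-2}$, $\vartheta_{-1}$, and $(\xi_i)_{i\le n-2}$. Then $\vartheta_n=c_n+\xi_{n-1}$, where $c_n$ is $\CF_n$-measurable, uniformly distributed, and independent of the forcing. The conditional law of $V_n$ given $\CF_n$ is the image of $\nu_n$ under $\xi\mapsto-\cos(c_n+\xi)$. Let $Y_n$ be the event that this law assigns mass at most $1-\delta$ to every interval of length $\delta$.

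If $\nu_n$ is not a point mass, then neither is its image, except for finitely many values of $c_n$. The law of $(c_n,\nu_n)$ depends on neither $n$ nor $\lambda$. Hence the probability that $\nu_n$ is not a point mass while $Y_n$ fails is a number $\beta(\delta)$, independent of $n$ and $\lambda$, that tends to $0$ with $\delta$. In the notation of Proposition~\ref{p.nondet},
\[
\sigma\le\bbP(\nu_0,\dots,\nu_{S-1}\text{ are all point masses})+S\beta(\delta),\qquad q\le C\lambda^{-1/4}.
\]
By ergodicity of the forcing, we can make $\sigma$ as small as we like by choosing first $S$ and then $\delta$. Since $\E\log^+|2+\lambda\cos\vartheta_0|=\log\lambda+O(1)$, letting $\lambda\to\infty$ in Proposition~\ref{p.nondet} proves the first assertion. The forcing $\e\cos(2\pi2^nx)$ is nondeterministic by the argument given for Corollary~\ref{c.doubling}.

\end{document}
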